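\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sms}{\setminus}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Sharp asymptotics of the Hausdorff dimension at $-2$]{Sharp asymptotics of the Hausdorff dimension of quadratic Julia sets and of its derivatives at $-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

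\subjclass[2020]{Primary 37F44, Secondary 37F35}
\keywords{Hausdorff dimension, Julia sets, quadratic family, conformal measures}

\begin{abstract}
Let $d(\de)$ be the Hausdorff dimension of the Julia set of $z^2-2+\de$. We obtain a two-term expansion of $d$ at $0$, with terms of order $\sqrt{|\de|}$ and $|\de|\log|\de|$. It can be differentiated any number of times outside a cusp of order $3/2$ around $\R^+$. Jaksztas' formula for the directional derivative turns out to hold when $\dist(\de,\R^+)/|\de|^{4/3}\to\infty$, and this threshold is exact.

Up to $O(|\de|)$, the expansion is a lower bound for every complex parameter. We prove a matching upper bound under a summability condition. In particular, the two-term expansion is valid on a set of positive real parameters of Lebesgue density one at $0$.
\end{abstract}

\maketitle

\section{Introduction}

For $\de\in\C$ put $f_\de(z)=z^2-2+\de$. We write $d(\de)$ for the Hausdorff dimension of the Julia set of $f_\de$, and $\mc M$ for the Mandelbrot set of this family. The parameter $\de=0$ is the tip of $\mc M$, and its Julia set is the interval $I=[-2,2]$. Our subject is the behaviour of $d$ near this parameter. Let $\R^+=[0,\infty)$ and
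$$\rho(\de):=\frac{\dist(\de,\R^+)}{|\de|},\qquad \mc U_L:=\big\{\de\neq0:\rho(\de)\ge L\sqrt{|\de|}\big\}.$$

Outside $\mc M$ the function $d$ is real-analytic \cite{Ru}. Rivera-Letelier \cite{RL} showed that, for $L$ large, $\mc U_L$ misses $\mc M$ near $0$, and that $d(\de)\to1$ as $\de\to0$ in $\mc U_L$. Fan, Jiang and Wu \cite{FJW} found that $1-d(\de)$ is comparable to $\sqrt{|\de|}$ for small $\de<0$. For $\alpha\in[0,\pi]$ let
$$\Omega_{-2}(\alpha)=\Omega_{-2}(2\pi-\alpha):=\frac{1}{\sqrt6\,\pi\log2}\Big(\cos\alpha-\frac12\sqrt{\sin\alpha}\int_\alpha^\pi\sqrt{\sin x}\,dx\Big),$$
and let $d'_v(\de)$ denote the derivative of $d$ at $\de$ in the radial direction $v=\de/|\de|$. The starting point of this paper is a result of Jaksztas \cite{J}.

\medskip\noindent\textbf{Theorem J.} \emph{If $\de\to0$ along a fixed ray $\arg\de=\alpha\in(0,2\pi)$, then $\sqrt{|\de|}\,d_v'(\de)\to\Omega_{-2}(\alpha)$.}\medskip

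For the remaining direction $\alpha=0$, Jaksztas conjectured a lower bound with the constant
$$\Omega:=2\Omega_{-2}(0)=\frac{\sqrt6}{3\pi\log2}.$$
That conjecture was settled by Dobbs, Graczyk and Mihalache. Of their results below, the first is from \cite{DGM1} and the other two are from \cite{DGM2}.

\medskip\noindent\textbf{Theorem DGM.} \emph{(1) There is $K>0$ such that $d(\de)\le1+K|\log\de|\sqrt\de$ on a subset of $\R^+$ of Lebesgue density one at $0$.}

\emph{(2) For every $\theta>0$, the lower limit of $(d(\de)-1)/\sqrt{|\de|}$, as $\de\to0$ in the cusp $\re\de\ge0$, $|\im\de|\le(\re\de)^{1+\theta}$, equals $\Omega$.}

\emph{(3) For every $\kappa>0$, this quotient tends to $\Omega$ along those $\de\in\mc M$ for which the orbit of the critical value avoids $B(0,\kappa)$.}\medskip

All our results compare $d$ with the function
$$F(\de):=1+\Theta(\de)+\frac12\Theta(\de)^2\log|\de|,\qquad\text{where}\quad\Theta(\de):=2\Omega_{-2}(\arg\de)\sqrt{|\de|}.$$
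The main theorem is the following.

\begin{thm}\label{thm:main}
There are $L,\de_*>0$ and constants $K_k$ such that, for $\de\in\mc U_L\cap B(0,\de_*)$ and $k\ge0$, every partial derivative $\partial^k$ of order $k$ satisfies
$$\big|\partial^k(d-F)(\de)\big|\le K_k\,|\de|^{1-k}\rho(\de)^{-k-1/2}.$$
In particular, uniformly in this region, with $\alpha=\arg\de$,
\begin{equation}\label{eq:radial}
\sqrt{|\de|}\,d'_v(\de)=\Omega_{-2}(\alpha)+2\Omega_{-2}(\alpha)^2\sqrt{|\de|}\log|\de|+O\big(\sqrt{|\de|}\,\rho(\de)^{-3/2}\big).
\end{equation}
\end{thm}

Thus $\sqrt{|\de|}\,d'_v(\de)-\Omega_{-2}(\arg\de)\to0$ whenever $\de\to0$ and $\dist(\de,\R^+)/|\de|^{4/3}\to\infty$. No constant lower bound on the last quotient would suffice, as the next theorem shows.

\begin{thm}\label{thm:sharp}
Let $\de_n=\frac38\pi^24^{-n}$, $\tau\in\C\sms\R$ and $\de=\de_n+\tau\de_n^{4/3}$. Then
$$\lim_{n\to\infty}\sqrt{|\de|}\,d'_v(\de)=\Omega_{-2}(0)-\frac{2}{3\pi^2\log2}\,\frac{\re\tau}{|\tau|^{5/2}}.$$
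\end{thm}

Every real number occurs as such a limit. In particular the derivative is negative at some parameters of arbitrarily small positive argument.

Next we allow arbitrary parameters, including those of $\mc M$. Write
$$D_n:=|(f_\de^n)'(-2+\de)|,\qquad N:=\big\lfloor\log_4(1/|\de|)\big\rfloor,\qquad\sigma(\de):=\sum_{n\ge N}D_n^{-1/2}.$$

\begin{thm}\label{thm:all}
There are $K,\sigma_0>0$ such that for all sufficiently small $\de\in\C\sms\{0\}$:
\begin{enumerate}
\item $d(\de)\ge F(\de)-K|\de|$;
\item $d(\de)\le F(\de)+K\sqrt{|\de|}\,\sigma(\de)$, provided $\sigma(\de)\le\sigma_0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:typ}
For every $\theta>0$ there is $K$ such that, for all small $r>0$, the set $\{\de\in(0,r):|d(\de)-F(\de)|>K\de\}$ has Lebesgue measure at most $\theta r$. Consequently, on a subset of $\R^+$ of density one at $0$,
$$d(\de)=1+\Omega\sqrt\de+\Big(\frac{\Omega^2}{2}+o(1)\Big)\de\log\de.$$
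\end{thm}

Theorem \ref{thm:typ} replaces the factor $K|\log\de|$ in Theorem DGM (1) by the exact constant, and gives the next term. This determines the asymptotics asked for in the quadratic version of Yoccoz's question, see \cite{DGM1}. Together with Theorem \ref{thm:all} (1) it also gives the lower envelope to second order:
$$\liminf_{\de\to0^+}\frac{d(\de)-1-\Omega\sqrt\de}{\de|\log\de|}=-\frac{\Omega^2}{2}.$$

\medskip\noindent\textbf{Remark.} Some hypothesis is needed in Theorem \ref{thm:all} (2). Parameters with $d=2$ accumulate at $0$ \cite{Sh}, and $d$ does not tend to $1$ along $\R^+$ either \cite{DGM1}. We do not claim that our hypothesis is necessary.\medskip

The proofs do not use Theorems J and DGM. We express the exponent of an arbitrary conformal measure through the value of its Riesz potential at one point of the critical orbit, and we follow this potential along the orbit. The recursion that we use is an analogue, for absolute values, of the action of the Ruelle operator on Cauchy kernels in \cite{LSY,L}. The series $\sum D_n^{-1/2}$ goes back to \cite{NS}; see \cite{GS} for summability in complex dynamics. The rescaling near the critical point comes from \cite{J}, and the role of the small transverse segment there was brought out in \cite{DGM1,DGM2}. For the derivatives we complexify the parameter, as in \cite{Ru}, and treat the weight as a rare perturbation, in the spirit of \cite{KL}.

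Notation: $|\de|$ is always assumed to be small enough. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute unless a dependence is indicated. We write $m(u)=\int u\,dm$, and $\ell$ is the Lebesgue measure on $I$.

\section{Normalization and conjugation close to the fixed point}

Let $p$ be the fixed point of $f_\de$ near $2$. Put $a=p/2$, $\ve=4-2p=\frac23\de+O(\de^2)$ and $\eta=\sqrt{|\ve|}\asymp2^{-N}$. Since $\ve$ is real for real $\de$, we have $\rho(\ve)\asymp\rho(\de)=:\rho$. We work with
$$g(z):=f_\de(az)/a=az^2+c_0,\qquad a=1-\ve/4,\quad c_0=-2+\ve.$$
Its Julia set and filled Julia set are denoted by $\mc J$ and $\mc K$. We put $c_n=g^n(c_0)$, so that $D_n=|(g^n)'(c_0)|$, and $g_0(z)=z^2-2$.

We have $2-g(z)=a(4-z^2)$. Hence $g(\pm2)=2$, the multiplier at $2$ is $\la=4a$, and for $w=g(z)$,
\begin{equation}\label{eq:phi}
|g'(z)|\,\frac{|4-z^2|^{1/2}}{|4-w^2|^{1/2}}=\frac2{\phi(w)},\qquad\phi(w):=\Big|\frac{w+2}{w-c_0}\Big|^{1/2}.
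\end{equation}

\subsection{Location of the preimages}
Write $z=2\cos(\vartheta(z)+i\beta(z))$ with $\vartheta(z)\in[0,\pi]$ and $\beta(z)\in\R$.

\begin{lem}\label{lem:angle}
On $\mc K$ we have $\beta=O(\eta)$. If $z\in\mc K$ and $\re z\ge0$, then $\vartheta(z)=\vartheta(g(z))/2+O(\eta)$ and $\vartheta(-z)=\pi-\vartheta(z)$.
\end{lem}

\begin{proof}
On $\mc K\subset B(0,3)$ we have $g(z)=2\cos(2\vartheta+2i\beta)+O(\eta^2)$. Moving a point by $O(\eta^2)$ changes $\vartheta$ and $|\beta|$ by $O(\eta)$. So $|\beta(g(z))|\ge2|\beta(z)|-O(\eta)$, and we take the supremum over $\mc K$. If $\re z\ge0$, then $2\vartheta(z)\le\pi$, which gives the second claim.
\end{proof}

By induction, the $2^j$ preimages $z$ of any $w\in\mc K$ under $g^j$, counted with multiplicity, can be matched with the $2^j$ dyadic subintervals of $[0,\pi]$ so that $\vartheta(z)$ is within $O(\eta)$ of its interval. Let $Pu(w)$ be the average of $u$ over the two preimages of $w$. For $u=\mathbf 1_{\{\vartheta\le x\}}-x/\pi$, $x\in[0,\pi]$, we obtain
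\begin{equation}\label{eq:riemann}
|P^ju|\lesssim2^{-j}\quad\text{on }\mc K,\qquad 1\le j\le N.
\end{equation}

\subsection{The conjugation}
The branch $g_+^{-1}(w)=\sqrt{(w-c_0)/a}$ maps a neighbourhood of $\overline{B(2,3)}$ into $B(2,3)$, and its derivative there has modulus at most $2/3$. Let $\Phi=\lim\la^n(2-g_+^{-n})$ be its Koenigs map. It is univalent, holomorphic in $\de$, real for real data, and satisfies $\Phi\circ g_+^{-1}=\Phi/\la$. On $B(2,3)$,
$$\Phi=\Phi_0+O(\eta^2),\qquad\Phi_0(2\cos\theta)=\theta^2,$$
also after differentiation, and $\Phi(B(2,3))\supset B(0,2)$. For $j\ge1$ let
$$h_j:=-g_+^{-j}=-\Phi^{-1}(\la^{-j}\Phi).$$
This is the branch of $g^{-j}$ on $B(2,3)$ with $h_j(2)=-2$. We have $|h_j'|\asymp|\la|^{-j}$. If $h_j^0$ is the same map for $\de=0$, then
\begin{equation}\label{eq:hj}
4^j(h_j-h_j^0)=O(j\eta^2)\quad\text{in }C^1(B(2,3)),\qquad j\le N.
\end{equation}

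Put $\hat\ve=\Phi(-c_0)=\ve+O(\ve^2)$ and $\xi=\la^N\hat\ve$. Then $0.16\le|\xi|\le0.67$. For $1\le j\le N$ we have $\Phi(c_j)=\la^j\hat\ve$, $c_j\in B(2,0.8)$, $h_j(c_j)=c_0$ and $D_j\asymp4^j$. In particular $\sigma(\de)\gtrsim\eta$. Define
$$A(\zeta):=\int_0^\infty\big(|x-\zeta|^{-1/2}-x^{-1/2}\big)dx.$$

\begin{lem}\label{lem:A}
We have $A(\frac23\de)=2\pi\log2\cdot\Theta(\de)$ and $A(\xi)=2^NA(\frac23\de)+O(\eta)$. If $L$ is large and $\de\in\mc U_L$, then $\dist(c_N,\mc K\cup I)\gtrsim\rho$; in particular $\de\notin\mc M$.
\end{lem}

\begin{proof}
The function $A$ is continuous, homogeneous of degree $1/2$ and invariant under conjugation. For $\alpha\in(0,\pi)$ substitute $x=\cos\alpha-\sin\alpha\cot y$. Then $|x-e^{i\alpha}|^{-1/2}dx=\sqrt{\sin\alpha}\,\sin^{-3/2}y\,dy$. Since $\sin^{-3/2}y=(-2\cos y\,\sin^{-1/2}y)'-\sqrt{\sin y}$, we get
$$A(e^{i\alpha})=2\cos\alpha-\sqrt{\sin\alpha}\int_\alpha^\pi\sqrt{\sin y}\,dy.$$
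This is the first identity. It also shows that $|\partial_\alpha A(e^{i\alpha})|\lesssim\rho(e^{i\alpha})^{-1/2}$.

For fixed $N$ write $\xi=4^N\frac23\de(1+q(\de))$. The function $q$ is holomorphic, real on $\R$, and $O(N4^{-N})$ on $B(0,2\cdot4^{-N})$. So $|\im q|\lesssim N|\im\de|$ and $\arg\xi=\arg\de+O(N\eta^2\rho)$. Hence $A(\xi)=2^NA(\frac23\de)+O(N\eta^2)$ and $\dist(\xi,\R^+)\asymp\rho$. The last claim follows from $c_N=2\cos\sqrt\xi+O(\eta^2)$ and Lemma \ref{lem:angle}.
\end{proof}

\section{Conformal measures}

A nonzero finite measure $m$ on $\mc J$ is \emph{$t$-conformal} if $m(g(E))=\int_E|g'|^tdm$ whenever $g$ is injective on the Borel set $E$. We quote three existence results.
\begin{itemize}
\item[(C1)] There is always a conformal measure whose exponent is the hyperbolic dimension, and so is at most $d(\de)$ (\cite{DU}, \cite{P}).
\item[(C2)] If $\de\notin\mc M$, there is a $d(\de)$-conformal measure \cite{Su}.
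\item[(C3)] If $0\in\mc J$, there are no parabolic cycles and $\sum D_n^{-1}<\infty$, then there is a $d(\de)$-conformal measure carried by the conical Julia set \cite[Theorem II]{RS}. In particular it has no atom at $0$.
\end{itemize}

In Sections 3--6, $m$ is any $t$-conformal measure with $t\le2$, and
$$s:=t/2,\qquad\Lambda:=2^{t-1},\qquad\Delta:=\eta+|t-1|.$$
Since $|g'|\le5$ on $\mc J$, we have $2\le5^t$, so $t\ge2/5$. Conformality gives $m(\{c_0\})=0$ and, for $u\ge0$,
\begin{equation}\label{eq:conf}
m(u)=2^{1-t}|a|^{-s}\int|w-c_0|^{-s}Pu(w)\,dm(w)+m(\{0\})u(0).
\end{equation}
So $m$ is invariant under $z\mapsto-z$. Using the maps $h_j$ we see that $m(B(\pm2,r))\lesssim r^tm(\mc J)$. Therefore $\mu:=|4-w^2|^{-s}m$ is finite. We normalize by $\mu(\mc J)=\pi$. Then
\begin{equation}\label{eq:mass}
m(\mc J)\asymp1,\qquad\mu(B(\pm2,r))\lesssim r^s.
\end{equation}
Let $\psi=\phi^t-1$, and let $\nu$ be the signed measure $\psi\mu$ plus an atom of mass $\Lambda\mu(\{0\})$ at $c_0$. Applying \eqref{eq:conf} to $|4-z^2|^{-s}u$ gives
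\begin{equation}\label{eq:mu}
\Lambda\mu(u)=\mu(Pu)+\nu(Pu),\qquad\text{and so}\qquad\pi(\Lambda-1)=\nu(\mc J).
\end{equation}
Finally we introduce the potentials
$$U(b):=\int|z-b|^{-s}dm(z),\quad U_0(b):=\int_I|x-b|^{-s}dx,\quad W:=U-U_0.$$
The last two are used only when $t\le3/2$; then $U_0$ is bounded.

\begin{lem}\label{lem:crude}
We have $t\ge1-O(\eta)$ and $|\nu|(\mc J)\lesssim\Delta$. If $m(\{0\})=0$, then $t-1\lesssim\eta+D_N^{-s}U(c_N)$.
\end{lem}

\begin{proof}
Let $B=B(c_0,\eta^2/10)$. On $B$ we have $\psi>0$, and off $B$ we have $|\psi|\lesssim\min(1,\eta^2/|w+2|)$. By \eqref{eq:mass}, $\int_{\mc J\sms B}|\psi|\,d\mu\lesssim\eta^{\min(t,1)}$. If $t<1$, then \eqref{eq:mu} gives $1-t\lesssim\eta^t\le\eta^{2/5}$, hence $\eta^t\lesssim\eta$ and $1-t\lesssim\eta$. So the negative part of $\nu$ always has mass $O(\eta)$, and \eqref{eq:mu} gives $|\nu|(\mc J)\lesssim\Delta$.

On $B$ we have $\psi\,d\mu\lesssim|w-c_0|^{-s}dm$, and $g^N$ is univalent with bounded distortion. Hence $\int_B\psi\,d\mu\lesssim D_N^{s-t}U(c_N)$, which proves the last claim.
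\end{proof}

We will often use that $\eta^t\lesssim\eta$, and that $\eta^{2-t}\lesssim\Delta$ if $t\le3/2$. For the latter, consider separately the cases $t-1\le1/|\log\eta|$ and $t-1>1/|\log\eta|$.

For a bounded Borel function $u$ on $B(0,3)$ put
$$\|u\|_*:=\sup|u|+\sup_{r>0}\frac1r\int_I\osc_{B(x,r)\cap B(0,3)}u\;dx.$$
Suppose that $u$ is locally Lipschitz off at most three points $z_i$, with $|\nabla u(z)|\le\sum\gamma_i(|z-z_i|)$ for nonincreasing functions $\gamma_i$. Treating separately those $x$ which lie within $2r$ of some $z_i$, we get
\begin{equation}\label{eq:star}
\|u\|_*\lesssim\sup|u|+\sum_i\int_0^1\gamma_i.
\end{equation}

\begin{prop}\label{prop:comp}
If $t\le3/2$, then $|m(u)-\ell(u)|\lesssim\Delta\|u\|_*$.
\end{prop}

\begin{proof}
Iterating \eqref{eq:mu} we have
$$\mu(u)=\Lambda^{-N}\mu(P^Nu)+\sum_{j=1}^N\Lambda^{-j}\nu(P^ju).$$
By Lemma \ref{lem:crude}, $\Lambda^{-j}\lesssim1$ for $j\le N$. So \eqref{eq:riemann} gives $|\mu\{\vartheta\le x\}-x|\lesssim\Delta$ for all $x\in[0,\pi]$. Coupling by quantiles, we obtain a measure on pairs $(w,\theta)\in\mc J\times[0,\pi]$ with marginals $\mu$ and $d\theta$, for which $|\vartheta(w)-\theta|\lesssim\Delta$ almost everywhere. By Lemma \ref{lem:angle}, such pairs satisfy
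$$w=2\cos\theta+O(\Delta),\qquad|4-w^2|^s=2\sin\theta+O(\Delta).$$
It remains to integrate $u(w)|4-w^2|^s-u(2\cos\theta)\,2\sin\theta$ with respect to this measure.
\end{proof}

Apply Proposition \ref{prop:comp} and \eqref{eq:star} to the functions $(\kappa(z)-\kappa(b))|z-b|^{-s}$ and $\max(|z-b|,r)^{-s}$. For $t\le3/2$ this gives
\begin{align}
(m-\ell)\big(\kappa\,|\cdot-b|^{-s}\big)&=\kappa(b)W(b)+O(\Delta)&&\text{if }|\kappa|+|\nabla\kappa|\le1,\ |b|\le3,\label{eq:loc}\\
|W(b)|&\lesssim\Delta r^{-s}&&\text{if }\dist(b,\mc J\cup I)\ge r.\label{eq:far}
\end{align}

We also need to move the curve of integration.

\begin{lem}\label{lem:move}
Let $1/4\le s\le3/4$ and $|\kappa|+|\nabla\kappa|\le1$. Let $\Gamma\subset\R$ be an interval of length at most $R$, and let $q:\Gamma\to\C$ satisfy $|q|,|q'|\le\beta\le1/2$. Then the integrals of $\kappa(z)|z-b|^{-s}|dz|$ over $\Gamma$ and over the curve $x\mapsto x+q(x)$ differ by $O_R(\beta^{1-s})$.
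\end{lem}

\begin{proof}
The points with $|x-b|\le2\beta$ contribute $O(\beta^{1-s})$ to each integral. Elsewhere the integrands differ by $O(\beta|x-b|^{-s}+\beta|x-b|^{-1-s})$.
\end{proof}

\section{Key formula}

\begin{prop}\label{prop:key}
If $t\le3/2$, then
$$2^t(\Lambda-1)=2\log2\cdot2^{(1-t)N}\Theta(\de)+\frac{1+O(\eta^2)}{\pi}D_N^{-s}W(c_N)+\frac{2^t\Lambda}{\pi}\mu(\{0\})+O(\eta\Delta).$$
\end{prop}

\begin{proof}
By \eqref{eq:mu} we have to compute $\int\psi\,d\mu$.

\emph{Step 1.} On $B(0,2)$ let $\hat m$ be the image of $|\Phi'|^tm$ under $\Phi$. By conformality it extends to a measure on $\C$ with $\hat m(\la E)=|\la|^t\hat m(E)$. The function
$$\hat U(\zeta'):=\int_\C\big(|\zeta-\zeta'|^{-s}-|\zeta|^{-s}\big)d\hat m(\zeta)$$
satisfies $\hat U(\la\zeta')=|\la|^s\hat U(\zeta')$.

Use the coordinate $\zeta=\Phi(-w)$, $|\zeta|\le1$, near $w=-2$. The quotients $(w+2)/\zeta$ and $(w-c_0)/(\zeta-\hat\ve)$ differ by $O(\eta^2)$. Therefore
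$$1+\psi=\Big|\frac{\zeta}{\zeta-\hat\ve}\Big|^s\big(1+O(\eta^2)\big),\qquad d\mu=2^{-t}|\zeta|^{-s}\big(1+O(|\zeta|)\big)d\hat m.$$
Moreover $|w+2|\,|\psi|\lesssim\eta^2(1+|\psi|)$ and $\int|\psi|\,d\mu\lesssim1$. The rest of $\mc J$ contributes $O(\eta^2)$ to $\int\psi\,d\mu$, and the set $|\zeta|>1$ contributes $O(\eta^2)$ to $\hat U(\hat\ve)$. Thus
\begin{equation}\label{eq:hat}
2^t\int\psi\,d\mu=\hat U(\hat\ve)+O(\eta^2)=|\la|^{-sN}\hat U(\xi)+O(\eta^2).
\end{equation}

\emph{Step 2.} Let $\chi$ be a smooth cut-off function, equal to $1$ on $B(\xi,1/20)$ and supported in $B(\xi,1/10)$. Since $\xi=\Phi(c_N)$,
$$\hat m\big(\chi|\cdot-\xi|^{-s}\big)=m\big(\kappa|\cdot-c_N|^{-s}\big),$$
where $\kappa$ is uniformly Lipschitz and $\kappa(c_N)=|\Phi'(c_N)|^s$. We apply \eqref{eq:loc}. In the resulting integral over $I$ we replace $|\Phi'|^t$ by $|\Phi'|$, and then $\Phi$ by $\Phi_0$ using Lemma \ref{lem:move}. The error is $O(|t-1|+\eta^{2-t})=O(\Delta)$, so
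$$\hat m\big(\chi|\cdot-\xi|^{-s}\big)=\int_0^\infty\chi(x)|x-\xi|^{-s}dx+|\Phi'(c_N)|^sW(c_N)+O(\Delta).$$

\emph{Step 3.} The remaining part of the integrand is $u=(1-\chi)|\zeta-\xi|^{-s}-|\zeta|^{-s}$. By a partition of unity write $u=\sum_{j\in\mathbb Z}u_j$, where $u_j$ is supported in $|\la|^{j-2}\le|\zeta|\le|\la|^j$ and
$$|u_j|+|\la|^j|\nabla u_j|\lesssim M_j:=\min\big(|\la|^{-sj},|\la|^{-(s+1)j}\big).$$
Homogeneity and Proposition \ref{prop:comp} give
$$\hat m(u_j)=|\la|^{tj}\Big(\int_0^\infty u_j(\la^jx)\,dx+O(\Delta M_j)\Big).$$
Since $\arg\la=O(\eta^2)$, the last integral equals $|\la|^{-j}\int_0^\infty u_j\,dx+O(|j|\eta^2M_j)$. Hence
$$\Big|\hat m(u_j)-\int_0^\infty u_j\,dx\Big|\lesssim\Delta(1+|j|)M_j\max\big(|\la|^{tj},|\la|^j\big),$$
and the sum over $j$ is $O(\Delta)$. Changing the exponent $s$ to $1/2$ in the integrals over $\R^+$ costs $O(|t-1|)$. Altogether,
$$\hat U(\xi)=A(\xi)+|\Phi'(c_N)|^sW(c_N)+O(\Delta).$$
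We substitute this into \eqref{eq:hat}. The statement follows from Lemma \ref{lem:A} and the relations $|\la|^{-sN}=2^{-tN}(1+O(N\eta^2))$ and $|\Phi'(c_N)|D_N=|\la|^N(1+O(\eta^2))$.
\end{proof}

\begin{cor}\label{cor:key}
(1) If $m(\{0\})=0$ and $t\le3/2$, then $\Delta\lesssim\eta+D_N^{-s}|W(c_N)|$.

(2) If $\Delta\le K_1\eta$, then, with constants depending on $K_1$,
$$t\ge F(\de)+\frac{1+O(N\eta)}{2\pi\log2}D_N^{-1/2}W(c_N)+O(\eta^2),$$
and equality holds if $m(\{0\})=0$.

(3) If $L$ is large and $\de\in\mc U_L$, then $d(\de)=F(\de)+O(\eta^2\rho^{-1/2})=1+O(\eta)$.
\end{cor}

\begin{proof}
Part (1) is immediate from Proposition \ref{prop:key} and Lemma \ref{lem:crude}. In (2) we have
$$2^t(\Lambda-1)=2\log2\,(t-1)+O(\eta^2),\qquad2^{(1-t)N}=1+\tfrac12(t-1)\log|\de|+O(\eta),$$
and $D_N^{-s}=D_N^{-1/2}(1+O(N\eta))$. It remains to solve for $t-1$, using $\Theta^3\log^2|\de|=O(\eta^2)$.

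For (3) take $m$ from (C2). By Lemma \ref{lem:A}, $D_N^{-s}U(c_N)\lesssim(\eta^2/\rho)^s\le\eta^s$, so $t\le3/2$ by Lemma \ref{lem:crude}. By \eqref{eq:far}, $|W(c_N)|\lesssim\Delta\rho^{-s}$. Now (1) gives $\Delta\lesssim\eta$, and (2) gives the claim.
\end{proof}

\section{The potential along the critical orbit}

\begin{lem}\label{lem:rec}
(1) For every $b$ we have $U(b)\lesssim\sum_{k\ge1}|(g^k)'(b)|^{-s}$.

(2) If $t\le3/2$ and $b\ne0$, then $W(b)=|g'(b)|^{-s}W(g(b))+O(\Delta|b|^{-s})$.

(3) If $t\le3/2$, then $|W(b)|\lesssim\Delta\sum_{k\ge1}|(g^k)'(b)|^{-s}$.
\end{lem}

\begin{proof}
\emph{Step 1.} We may assume that the series in (1) converges. Put $U^T(b)=\int\min(|z-b|^{-s},T)\,dm$ and $B=B(b,|b|/2)$. Off $B$ the integrand is $O(|b|^{-s})$. On $B$ the map $g$ is injective, and both $|g'(z)|$ and $|g(z)-g(b)|/|z-b|$ equal $|g'(b)|(1+O(|z-b|/|b|))$. So, with $T'=T|g'(b)|^{-s}$, conformality gives
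$$|g'(b)|^{-s}U^{T'}(g(b))\ge\int_B\min(|z-b|^{-s},T)\Big(1-O\Big(\frac{|z-b|}{|b|}\Big)\Big)dm.$$
As $s\le1$, the error term is $O(|b|^{-s})$. Thus $U^T(b)\le|g'(b)|^{-s}(U^{T'}(g(b))+O(1))$, and by iteration
$$U^T(b)\lesssim T|(g^n)'(b)|^{-2s}+\sum_{k=1}^n|(g^k)'(b)|^{-s}.$$
Letting $n\to\infty$ and then $T\to\infty$ proves (1).

\emph{Step 2.} For $|b|\ge3$, (2) follows from \eqref{eq:far}. Let $|b|<3$. By conformality,
$$|g'(b)|^{-s}U(g(b))=\frac12\int|2z|^t|2b|^{-s}|z^2-b^2|^{-s}dm.$$
Since $m$ is symmetric, we obtain the exact identity
$$U(b)=|g'(b)|^{-s}U(g(b))+|b|^{-s}m\big(G(\cdot/b)\big),\quad G(z):=\frac{|z+1|^s+|z-1|^s-2^s|z|^t}{2|z^2-1|^s}.$$
The function $G$ is bounded. Its gradient is $O(|z\mp1|^{-s})$ near $\pm1$, $O(|z|^{t-1})$ near $0$, and $O(|z|^{-1-s})$ near $\infty$. These majorants are integrable, so \eqref{eq:star} gives $\|G(\cdot/b)\|_*\lesssim1$ uniformly in $b$. Hence we may replace $m$ by $\ell$ in the last term, with error $O(\Delta|b|^{-s})$. Next,
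$$|b|^{-s}\ell\big(G(\cdot/b)\big)=U_0(b)-|2b|^{-s}\int_0^4(2\sqrt y)^{t-1}|y-b^2|^{-s}dy.$$
The integral equals $U_0(g_0(b))+O(|t-1|)$, which is $U_0(g(b))+O(\Delta)$ by Lemma \ref{lem:move}. This proves (2).

\emph{Step 3.} Assume that the series converges, and iterate (2). By (1), the remainder $|(g^n)'(b)|^{-s}W(g^n(b))$ is bounded by a constant times the tail $\sum_{k\ge n}|(g^k)'(b)|^{-s}$, so it tends to $0$. This gives (3).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:all} (2)}]
If $\rho$ is bounded away from $0$, use Corollary \ref{cor:key} (3) and $\sigma\gtrsim\eta$. If $\rho$ is small, then $F(\de)>1$, so we may assume that $d(\de)\ge1$.

Let $\sigma\le\sigma_0<1$. Then $D_n\to\infty$, so $c_0$ lies in no bounded Fatou component. In particular there are no parabolic cycles. By (C2) or (C3) there is a conformal measure $m$ with $t=d(\de)$ and $m(\{0\})=0$. Since $s\ge1/2$, we have $\sum_{n\ge N}D_n^{-s}\le\sigma$.

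Lemmas \ref{lem:crude} and \ref{lem:rec} (1) give $t-1\lesssim\eta+\sigma$, so $t\le3/2$ if $\sigma_0$ is small. Lemma \ref{lem:rec} (3) now gives
$$D_N^{-s}|W(c_N)|\lesssim\Delta\sigma.$$
By Corollary \ref{cor:key} (1), $\Delta\lesssim\eta+\Delta\sigma$. Hence $\Delta\lesssim\eta$ if $\sigma_0$ is small, and Corollary \ref{cor:key} (2) yields $d(\de)=F(\de)+O(\eta\sigma)$.
\end{proof}

\section{The potential close to $0$}

In this section $\Delta\le K_1\eta$, and constants may depend on $K_1$. The error in Lemma \ref{lem:rec} (2) is large when $b$ is near $0$. For $\rho$ small we now find the leading term of $W$ there, and it is positive. It comes from the vertical segment in $g^{-1}(I)$. Put
$$W_-:=\sup_{b\in\C}\max(0,-W(b))<\infty,\qquad S(b):=\int_{-\eta}^\eta|iy-b|^{-1/2}dy.$$

\begin{lem}\label{lem:zero}
For every $\theta>0$ there are $r_0,K_\theta>0$ with the following property. If $|b|,\rho,\eta\le r_0$ and $r=|b|+\eta$, then
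$$W(b)\ge S(b)-\theta\eta r^{-1/2}-K_\theta r^{1/2}W_-.$$
If in addition $m(\{0\})=0$ and $|b|\ge\eta$, then
$$|W(b)-S(b)|\le\theta\eta r^{-1/2}+K_\theta r^{1/2}\big(|W(c_j)|+|W(b')|\big),$$
where $1\le j\le N$, $4^{-j}\asymp_\theta r^2$, and $b'\in B(2,1)$ satisfies $h_j(b')=g(b)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $R$ be large and $r_0$ much smaller than $1/R$. Let $\chi$ be a smooth radial cut-off function, equal to $1$ on $B(0,Rr)$ and supported in $B(0,2Rr)$. Put $u=\chi|\cdot-b|^{-s}$. By Proposition \ref{prop:comp} and \eqref{eq:star},
$$W(b)=m(u)-\ell(u)+O\big(\eta(Rr)^{-1/2}\big).$$
If $|b|\le\eta/R$, we multiply $u$ by one more cut-off function, vanishing on $B(0,2\eta/R)$ and equal to $1$ off $B(0,3\eta/R)$. This does not increase $m(u)$. Its effect on $\ell(u)$ and on $S(b)$ is $O((\eta/R)^{1/2})=O(\eta(Rr)^{-1/2})$. Fix $R$ so that all these errors add up to at most $\theta\eta r^{-1/2}/2$. From now on constants may depend on $R$.

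\emph{Step 2.} Let $\tilde u(z)=r^su(rz)$, $\tilde b=b/r$ and
$$V(Y):=\tfrac12|Y|^{-s}\big(\tilde u(\sqrt Y)+\tilde u(-\sqrt Y)\big).$$
This function is supported in $|Y|\le4R^2$, and
\begin{equation}\label{eq:V}
V=\kappa_0+\kappa_1|Y|^{-s}+\kappa_2|Y-\tilde b^2|^{-s}
\end{equation}
with nonnegative, uniformly Lipschitz, compactly supported functions $\kappa_i$. Indeed, if the second cut-off was used, then $V$ itself is Lipschitz. Otherwise $|\tilde b|\ge1/(R+1)$, so the two singularities are separated. Near $Y=0$ we use that the even part of a $C^2$ function of $z$ is a Lipschitz function of $z^2$.

Let $j$ be maximal with $4^{-j}\ge100R^2r^2$. Then $1\le j\le N$, and $g(B(0,2Rr))\subset h_j(B(2,1))$ by Koebe's theorem. Put
$$H(w):=\frac{h_j(w)-c_0}{ar^2},\qquad w\in B(2,3).$$
This map is univalent, $|H'|\asymp1$, $H(c_j)=0$ and $H(b')=\tilde b^2$. Applying \eqref{eq:conf} and then the change of variables $h_j$, we get
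$$m(u)\ge2^{1-t}r^s\,m\big(V(H)|H'|^t\big),$$
with equality if $m(\{0\})=0$. By \eqref{eq:V}, \eqref{eq:loc} and Proposition \ref{prop:comp},
$$m\big(V(H)|H'|^t\big)=\int_1^2V(H(x))|H'(x)|\,dx+k_1W(c_j)+k_2W(b')+O(\eta),$$
where $0\le k_1,k_2\lesssim1$.

\emph{Step 3.} Compare $H$ with the real map $H_0=(h_j^0+2-\eta^2)/r^2$. The interval $H_0([1,2])$ starts at $-\eta^2/r^2$ and extends beyond the support of $V$. By \eqref{eq:hj} and $|\ve-\eta^2|\lesssim\rho\eta^2$, the $C^1$ distance from $H$ to $H_0$ is $O(\beta)$, where
$$\beta=j\eta^2+\rho\eta^2/r^2.$$
As $\beta\ge\eta^2$, we have $\beta^{1-s}\lesssim\beta^{1/2}$. Lemma \ref{lem:move} and the substitutions $Y=x^2$, $Y=-y^2$ show that
\begin{align*}
\int_1^2V(H)|H'|\,dx&=\int_{-\eta^2/r^2}^\infty V(Y)\,dY+O(\beta^{1/2})\\
&=\int_\R\tilde u(x)\,dx+\int_{-\eta/r}^{\eta/r}\tilde u(iy)\,dy+O(\beta^{1/2}).
\end{align*}
Multiply by $2^{1-t}r^s$ and scale back. Since $r^{t-1}=1+O(\eta|\log r|)$, we obtain $\ell(u)+S(b)$, up to the errors of Step 1 and an error of order
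$$r^{1/2}\big(\eta|\log r|+\beta^{1/2}\big)\lesssim\eta r^{-1/2}\big(r|\log r|+\rho^{1/2}\big).$$
For $r_0$ small this is at most $\theta\eta r^{-1/2}/2$. Both statements follow.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:all} (1)}]
Take $m$ from (C1). We may assume that $t\le F(\de)$, so $\Delta\lesssim\eta$ by Lemma \ref{lem:crude}. By Corollary \ref{cor:key} (2) it suffices to prove that $W(c_N)\ge-O(\eta)$.

Apply Lemma \ref{lem:zero} with $\theta=1$. Since $S(b)\ge2\eta r^{-1/2}$, after decreasing $r_0<1/2$ we have
\begin{equation}\label{eq:quarter}
W(b)\ge-W_-/4\qquad\text{if }|b|\le r_0\text{ and }\rho\le r_0.
\end{equation}
If $\rho>r_0$, the claim follows from Lemma \ref{lem:A} and \eqref{eq:far}. So let $\rho\le r_0$.

Let $|b|\le3$. Formula \eqref{eq:phi} for $\de=0$ gives
$$|(g_0^k)'(b)|=2^k|4-g_0^k(b)^2|^{1/2}|4-b^2|^{-1/2},\qquad b\ne\pm2.$$
So $|(g_0^k)'(b)|>1/2$ if $|g_0^k(b)|<r_0$. If the $g_0$-orbit of $b$ never enters $B(0,r_0)$, these derivatives are unbounded; this is also true for $b=\pm2$. By compactness there is $n$ such that, for small $\de$, every $b$ with $|b|\le3$ admits $0\le k\le n$ for which $|g^i(b)|>r_0/2$ for all $i<k$, and
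$$\text{either}\quad|g^k(b)|<r_0\ \text{ and }\ |(g^k)'(b)|>1/2,\qquad\text{or}\quad|(g^k)'(b)|>10.$$
In both cases Lemma \ref{lem:rec} (2) and \eqref{eq:quarter} give $W(b)\ge-W_-/2-O(\eta)$. For $|b|>3$ the same bound follows from \eqref{eq:far}. Hence $W_-\le W_-/2+O(\eta)$, that is, $W_-\lesssim\eta$.
\end{proof}

\section{Typical real parameters}

We use the theorem of Benedicks and Carleson \cite[Theorem 1]{BC}, in the form recalled in \cite[Section 1.1]{DGM1}. It provides $k_0,\gamma_0>0$ such that
$$\mc A:=\{\de>0:D_n\ge k_0e^{\gamma_0n}\text{ for all }n\ge1\}$$
has one-sided Lebesgue density one at $0$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:typ}}]
Fix an integer $M$ such that $\sum_{n>MN}D_n^{-1/2}\lesssim2^{-N}$ on $\mc A$. Let $Q=(4^{-N-1},4^{-N}]$, and for $N\le n\le MN$ put
$$G_n:=\{\de\in Q:|c_k|\ge2^{-N/2}\text{ for }N\le k<n\}.$$

\emph{Step 1.} Let $\de\in G_n$. All the points $c_k$ lie in $(-2,2)$. For $1\le k\le n$ we have $c_k+2\gtrsim2^{-N}$, so $\phi(c_k)=1+O(2^{-N})$. By \eqref{eq:phi},
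\begin{equation}\label{eq:Dk}
D_k\asymp2^{k+N}\sqrt{4-c_k^2},\qquad N\le k\le n.
\end{equation}
If $c_k\ge0$, then $4-c_k^2=a(2+c_k)(4-c_{k-1}^2)\ge4-c_{k-1}^2$. If $c_k<0$, then $4-c_k^2\ge2(2+c_k)$. By induction $4-c_k^2\gtrsim2^{-N}$ for $N\le k\le n$, and thus $D_k\gtrsim2^k$ for all $k\le n$. With $c=-2+\de$, dominated convergence now gives
$$\frac{\frac{d}{d\de}f_\de^n(c)}{(f_\de^n)'(c)}=1+\sum_{k=1}^n\frac1{(f_\de^k)'(c)}=1-\sum_{k\ge1}4^{-k}+o(1)=\frac23+o(1),$$
uniformly as $N\to\infty$. Since $c_n=f_\de^n(c)/a$, the angle $\theta_n=\arccos(c_n/2)$ satisfies $|d\theta_n/d\de|\asymp2^{n+N}$ on $G_n$.

\emph{Step 2.} In particular $\theta_n$ is monotone on each component of $G_n$. So each such component contains at most two components of $G_{n+1}$, and $G_n$ has at most $2^{n-N}$ components. Therefore the image under $\theta_n$ of the Lebesgue measure on $G_n$ has density $O(4^{-N})=O(|Q|)$. Together with \eqref{eq:Dk} this gives
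$$|G_n\sms G_{n+1}|\lesssim2^{-N/2}|Q|,\qquad\int_{G_n}D_n^{-1/2}d\de\lesssim2^{-(n+N)/2}|Q|.$$
Summing over $n$, we get $|Q\sms G_{MN}|=o(|Q|)$ and $\int_{G_{MN}\cap\mc A}\sigma\,d\de\lesssim2^{-N}|Q|$. By Markov's inequality, $\sigma(\de)\le T\sqrt\de$ outside a subset of $Q$ of relative measure $O(1/T)+o(1)$. For the remaining parameters Theorem \ref{thm:all} gives $|d-F|\lesssim T\de$. Summing over the intervals $Q$ proves the first statement. It follows that the set where $|d-F|\le\de\sqrt{|\log\de|}$ has density one, which gives the second.
\end{proof}

\section{Thermodynamic formalism with complex weights}

In this section $\de\in\mc U_L$ with $L$ large.

\subsection{Coding}
\begin{lem}\label{lem:cut}
For $w\in\mc K\cup I$ we have $\dist(w,g(i\R))\gtrsim\rho\,(|w+2|+\eta^2)$.
\end{lem}

\begin{proof}
Note that $g(i\R)+2=\ve-a\R^+$. The points of this ray have real part at most $\re\ve$, and imaginary part of modulus at least $|\im\ve|$. This gives the estimate for real $w\ge-2$.

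Any $w\in\mc K\sms\{-2\}$ near $-2$ equals $h_j(w')$ with $w'\in\mc K$ and $|w'-2|\asymp1$. By Lemma \ref{lem:angle}, $\arg\Phi(w')=O(\eta)$, so $\arg(w+2)=O(\eta+j\eta^2)$. Hence every $w\in\mc K$ is within $O(\eta(|w+2|+\eta^2))$ of the real point $-2+|w+2|$. As $\rho\ge L\eta$, the lemma follows.
\end{proof}

So $\mc J$ misses the imaginary axis, and each of its points has an itinerary $\om=\om_0\om_1\dots\in\{+,-\}^{\mathbb N}$ given by the signs of the real parts along its orbit. For $\de<0$ this coding is a bijection. The Julia set moves holomorphically over the simply connected set $\mc U_L\cap B(0,\de_*)$, and the motion preserves itineraries. So the coding is always a bijection, and the point $w(\om)$ with itinerary $\om$ is holomorphic in $\de$.

Let $x(\om)\in I$ be the corresponding point for $g_0$, so that $x(\pm\om)=\pm\sqrt{x(\om)+2}$. Lemma \ref{lem:angle} gives $w(\om)=x(\om)+O(\eta)$. Let $X=\{\om:\om_0=-\}$. For $\om\in X$ and $k\ge0$, the identity $2-g(z)=a(4-z^2)$ gives
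\begin{equation}\label{eq:prod}
w({-}{+}^k\om)+2=(2-w(\om))\prod_{i=1}^{k+1}\frac1{a\,(2+w({+}^i\om))}.
\end{equation}
All factors lie near $\R^+$. We define $\log(w({-}{+}^k\om)+2)$ as the sum of their principal logarithms. Since $g_+^{-1}$ contracts, $w({+}^i\om)-x({+}^i\om)=O((2/3)^i\eta+\eta^2)$. Therefore
\begin{equation}\label{eq:cone}
\log\big(w({-}{+}^k\om)+2\big)=\log y_k(\om)+O(\eta+k\eta^2),\qquad y_k(\om):=x({-}{+}^k\om)+2\asymp4^{-k}.
\end{equation}

\begin{lem}\label{lem:holder}
If $\om$ and $\om'$ agree in the first $j$ places, then $|w(\om)-w(\om')|\lesssim\eta^{-3}(4/5)^j$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $w=g(z)\in\mc J$. Distinguishing the cases $\re w>0$ and $\re w<0$, we see from $|4-w^2|=|a||4-z^2||w+2|$ that
$$|g'(z)|\Big(\frac{|4-z^2|+\eta^2}{|4-w^2|+\eta^2}\Big)^{1/2}\ge1.99\Big(\frac{|w-c_0|}{|w+2|+\eta^2}\Big)^{1/2}.$$
The right side is at least $1.9$ if $|w+2|\ge30\eta^2$. Otherwise it is $\gtrsim\rho^{1/2}\gtrsim2^{-N/2}$, and along an orbit such times are at least $N-O(1)$ apart. As $1.9/\sqrt2>1.3$, we obtain $|(g^n)'|\gtrsim\eta^2\,1.3^n$ on $\mc J$.

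\emph{Step 2.} By \eqref{eq:cone}, $|w(\om)-x(\om)|\lesssim\eta(x(\om)+2+\eta^2)$ for all $\om$. So two points $w,w'$ whose itineraries agree in the first $3N$ places satisfy $|w-w'|\lesssim\eta(|w+2|+\eta^2)$. By Lemma \ref{lem:cut} this is $O(1/L)$ times the distance from $w$ to the cut $g(i\R)$ of the two inverse branches. Hence their preimages $z,z'$ with the same first symbol satisfy $|z-z'|\le1.01|w-w'|/|g'(z)|$.

For $j>3N$ we apply this $j-3N$ times. By Step 1, $|w(\om)-w(\om')|\lesssim\eta^{-2}(4/5)^{j-3N}$, which gives the claim. For $j\le3N$ the claim is trivial.
\end{proof}

\subsection{The operator}
For $\om\ne{-}{+}^\infty$ and $w=w(\om)$ put
$$l_\de(\om):=\log(w+2)-\log a-\log\frac{w-c_0}{a}.$$
The first logarithm was defined above if $\om_0=-$; all others are principal, which is legitimate by Lemma \ref{lem:cut}. The function $l_\de(\om)$ is holomorphic in $\de$. Moreover $l_{\bar\de}=\overline{l_\de}$, $\re l_\de=2\log\phi(w)$, and $l_\de(\om)=O(\eta^2)$ if $\om_0=+$.

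Fix $\de$, with its $\ve,\eta,\rho,N$. Let $(\de_1,\de_2)$ range over the bidisc
$$\mathbb B:=B\big(\de,\rho|\de|/10\big)\times B\big(\bar\de,\rho|\de|/10\big).$$
Both parameters lie in $\mc U_{L/2}$. The corresponding $\ve_1,\ve_2$ satisfy $|y-\ve_i|\asymp|y-\ve|$ for $y\ge0$. Let $t\in\C$ with $|t-1|\le K_2\eta$, where $K_2$ is a large constant; implied constants may depend on it. Put $\varphi=\exp(\frac t4(l_{\de_1}+l_{\de_2}))$ and, for $\om\in X$,
$$\Psi_k(\om):=2^{(1-t)(k+1)}\varphi({-}{+}^k\om)\prod_{i=1}^k\varphi({+}^i\om)-1.$$
On functions on $X$ we define $\mc L=\mc L_0+\mc D$, where
$$\mc L_0u(\om):=\sum_{k\ge0}2^{-k-1}u({-}{+}^k\om),\qquad\mc Du(\om):=\sum_{k\ge0}2^{-k-1}\Psi_k(\om)\,u({-}{+}^k\om).$$

Let $\E$ be the expectation for the uniform Bernoulli probability on $X$. Let $\var_ju$ and $O_ju$ be, respectively, the supremum and the expectation of the oscillation of $u$ on the cylinder $[\om_0\dots\om_j]$. We use the norm
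$$\|u\|:=\sup|u|+\sup_{j\ge0}2^{j/600}\var_ju.$$
Directly from the definition, $\mc L_01=1$, $\E\mc L_0=\E$, $\var_j\mc L_0u\le\var_{j+1}u$ and $O_j\mc L_0u\le O_{j+1}u$. So $1$ is a simple isolated eigenvalue of $\mc L_0$, and
\begin{equation}\label{eq:L0}
\sup|\mc L_0^ju-\E u|\le O_ju.
\end{equation}

We extend $\Theta$ and $F$ holomorphically to $\mathbb B$ by the principal-branch formulas
$$A(\zeta_1,\zeta_2):=\int_0^\infty\big((y-\zeta_1)^{-1/4}(y-\zeta_2)^{-1/4}-y^{-1/2}\big)dy,$$
$$\Theta(\de_1,\de_2):=\frac{A(\frac23\de_1,\frac23\de_2)}{2\pi\log2},\qquad F(\de_1,\de_2):=1+\Theta+\tfrac14\Theta^2\log(\de_1\de_2).$$
For $\de_2=\bar\de_1$ these are the old functions, by Lemma \ref{lem:A}. On $\mathbb B$ we have $\Theta=O(\eta)$.

\begin{prop}\label{prop:D}
The following estimates hold.
\begin{enumerate}
\item $\sum_k2^{-k}\E|\Psi_k|\lesssim\eta$.
\item $\E\mc D1=2\log2\,\big(1-t+2^{(1-t)N}\Theta(\de_1,\de_2)\big)+O(\eta^2\rho^{-1/2})$.
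\item $\|\mc D\|\lesssim\eta^{9/10}\rho^{-1/2}$.
\item $\sum_jO_j(\mc D1)\lesssim\eta\rho^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} For $y>0$ put
$$\psi_0(y):=\frac{y^{1/2}}{(y-\ve_1)^{1/4}(y-\ve_2)^{1/4}}-1,\qquad Z(y):=\frac{\eta^2(y+\eta^2)^{1/2}}{|y-\ve|^{3/2}}.$$
Since $|y-\ve|\gtrsim\rho(y+\eta^2)$, we have $|\psi_0|+|y\psi_0'|\lesssim Z$ and $|yZ'|\lesssim Z/\rho$. Also
\begin{equation}\label{eq:int}
\int_0^\infty\frac{|\psi_0|}{\sqrt y}\,dy\lesssim\eta,\qquad\int_0^\infty\frac{Z}{\sqrt y}\,dy\lesssim\eta\rho^{-1/2}.
\end{equation}

Let $k\le4N$ and $y=y_k(\om)$. The logarithmic derivative of $y/(y-\ve_i)$ with respect to $\log y$ is $-\ve_i/(y-\ve_i)$. So \eqref{eq:cone} gives
$$l_{\de_i}({-}{+}^k\om)=\log\frac{y}{y-\ve_i}+O\Big(\frac{\eta^3}{|y-\ve|}\Big),$$
and this error is bounded. Moreover $|(1+\psi_0)\log\frac{y}{y-\ve_i}|\lesssim Z$, which controls the replacement of $t$ by $1$ in $\varphi$. Hence
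\begin{equation}\label{eq:Psi}
1+\Psi_k=2^{(1-t)(k+1)}\big(1+\psi_0(y_k)+O(\eta Z(y_k)+k\eta^2)\big),\qquad k\le4N.
\end{equation}
For $k>4N$, \eqref{eq:cone} gives $|1+\Psi_k|\lesssim2^{k/10}$. These terms contribute $O(\eta^3)$ to $\sum2^{-k}\sup|\Psi_k|$.

\emph{Step 2.} If $k$ is chosen with probability $2^{-k-1}$ and $\om$ according to $\E$, then $y_k(\om)$ has density $2/(\pi\sqrt{y(4-y)})$ on $[0,2]$. So (1) follows from \eqref{eq:int} and \eqref{eq:Psi}.

For (2), note that $\sum_k2^{-t(k+1)}-1=2\log2\,(1-t)+O(\eta^2)$. The error terms in \eqref{eq:Psi} contribute $O(\eta^2\rho^{-1/2})$. Since $2^{-k}\E|\psi_0(y_k)|\lesssim\eta2^{-|k-N|}$, the factor $2^{(1-t)(k+1)}$ in front of $\psi_0$ may be replaced by $2^{(1-t)N}$, with error $O(\eta^2)$. Finally,
$$\int_0^2\frac{2\psi_0(y)\,dy}{\pi\sqrt{y(4-y)}}=\frac1\pi A(\ve_1,\ve_2)+O(\eta^2)=2\log2\cdot\Theta(\de_1,\de_2)+O(\eta^2).$$
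The last equality holds because $\ve_i-\frac23\de_i=O(\eta^4)$ and $|\nabla A|\lesssim\eta^{-1}\rho^{-1/2}$. This proves (2).

\emph{Step 3.} Let $k\le4N$. We have $\sup|\psi_0(y_k)|\lesssim\min(1,4^{k-N})$, except for $O(1)$ values $k=N+O(1)$, where the bound is $\rho^{-1/2}$. The same bounds hold for $\eta Z(y_k)$. So
$$\sum_k2^{-k}\sup|\Psi_k|\lesssim\eta\rho^{-1/2}.$$
Let $j\ge60N$. By Lemmas \ref{lem:cut} and \ref{lem:holder} and by \eqref{eq:prod}, the logarithm of $1+\Psi_k$ oscillates by $O(\eta^{-6}(4/5)^j)=O(\eta^4\,0.9^j)$ on each cylinder $[\om_0\dots\om_j]$, uniformly in $k$. Therefore
\begin{equation}\label{eq:var}
\var_j\Psi_k\lesssim\eta^3\,0.9^j\,2^{k/10},\qquad j\ge60N.
\end{equation}
Thus $\|\Psi_k\|\lesssim\eta^{-1/10}\sup|\Psi_k|+\eta^32^{k/10}$. Since $\|\mc D\|\le\sum2^{-k-1}\|\Psi_k\|$, we get (3).

\emph{Step 4.} The cylinders $[\om_0\dots\om_j]\subset X$ have probability $2^{-j}$, and $y_k$ maps them onto intervals with disjoint interiors. So for any $C^1$ function $u$,
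$$O_j(u(y_k))\le2^{-j}\int_{y_k(X)}|u'(y)|\,dy.$$
We apply this to $\psi_0$, and also to $\eta Z$ in order to bound the supremum of the error term of \eqref{eq:Psi} on each cylinder. The derivatives of both functions are $O(Z/y)$. As $2^{-k}\asymp\sqrt{y_k}$, \eqref{eq:int} gives
$$O_j(\mc D1)\lesssim(2^{-j}+\eta)\,\eta\rho^{-1/2}.$$
We sum this over $j<60N$, and use \eqref{eq:var} for the remaining $j$. This proves (4).
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\emph{Step 1.} The family $\mc D$ is bounded, and each $\mc Du(\om)$ is holomorphic in $(\de_1,\de_2,t)$. So $\mc D$ is a holomorphic family of operators, and $\|\mc D\|\lesssim\eta^{2/5}$ by Proposition \ref{prop:D} (3). By analytic perturbation theory \cite[Chapter VII]{K}, $\mc L$ has a simple eigenvalue $\varkappa=1+O(\|\mc D\|)$, holomorphic in $(\de_1,\de_2,t)$. Its eigenfunction $h$, normalized by $\E h=1$, satisfies $\|h-1\|\lesssim\|\mc D\|$.

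We have $\varkappa=1+\E\mc Dh$ and $(\varkappa-\mc L_0)(h-1)=\mc Dh-\E\mc Dh$. Hence
$$h-1=\sum_{j\ge0}\big(\mc L_0^j\mc D1-\E\mc D1\big)+O(\|\mc D\|^2).$$
By \eqref{eq:L0} and Proposition \ref{prop:D} (3), (4), we get $\sup|h-1|\lesssim\eta\rho^{-1/2}$. Now Proposition \ref{prop:D} (1), (2) give
$$\varkappa-1=2\log2\,\big(1-t+2^{(1-t)N}\Theta(\de_1,\de_2)\big)+O(\eta^2\rho^{-1/2}).$$
If $K_2$ is large, Rouch\'e's theorem shows that $\varkappa-1$ has exactly one zero $t(\de_1,\de_2)$ in $|t-1|<K_2\eta$. This zero is simple, so it is holomorphic on $\mathbb B$. Since $\frac14\log(\de_1\de_2)=-N\log2+O(1)$, solving for $t$ yields
\begin{equation}\label{eq:bidisc}
t(\de_1,\de_2)=F(\de_1,\de_2)+O(\eta^2\rho^{-1/2})\quad\text{on }\mathbb B.
\end{equation}

\emph{Step 2.} Let $\de_2=\bar\de_1$ and $t=d(\de_1)$. By Corollary \ref{cor:key} (3), $|t-1|<K_2\eta$ if $K_2$ is large. Here $\varphi=\phi^t$. Take the measure $\mu$ associated with (C2) at $\de_1$, and put $\tilde\mu=\phi^t\mu$. By \eqref{eq:mu}, $\Lambda\tilde\mu(u)=\tilde\mu(P(\phi^tu))$. We decompose $X$ into the sets ${-}{+}^kX$ and the null set $\{{-}{+}^\infty\}$, and apply this identity $k+1$ times on the $k$-th set. The result is
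$$\int_X\mc Lu\,d\tilde\mu=\int_Xu\,d\tilde\mu.$$
Taking $u=h$, which is close to $1$, gives $\varkappa=1$. Thus $d(\de_1)=t(\de_1,\bar\de_1)$.

The first statement now follows from \eqref{eq:bidisc} and Cauchy's inequalities on $\mathbb B$. The case $k=1$ gives \eqref{eq:radial}, because
$$F'_v(\de)=\Omega_{-2}(\alpha)|\de|^{-1/2}+2\Omega_{-2}(\alpha)^2(\log|\de|+1).\qedhere$$
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sharp}}]
Let $\tau$ range over a compact subset of $\C\sms\R$; constants may depend on this set. Then $\rho\asymp\de_n^{1/3}\asymp\eta^{2/3}$. For large $n$ we have $\de\in\mc U_L$ and $N=n-1$. Take $m$ from (C2); by Corollary \ref{cor:key} (3), $\Delta\lesssim\eta$.

We have $4\xi=\frac{\pi^2}4(1+\tau\de_n^{1/3}+O(n\eta^2))$, and so
$$b:=c_n=2\cos\sqrt{4\xi}+O(\eta^2)=-\frac\pi2\tau\de_n^{1/3}(1+o(1)).$$
Also $2^n\eta\to\pi/2$, so \eqref{eq:phi} gives $D_n=(\pi/2+o(1))\eta^{-2}$.

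Apply the second part of Lemma \ref{lem:zero}, with $r\asymp\rho$. By \eqref{eq:far}, $|W(b)|\lesssim\eta\rho^{-1/2}$. Since $|g'(c_j)|\ge2$ for $j\le N$, Lemma \ref{lem:rec} (2) gives the same bound for all these $W(c_j)$. The point $g(b)+2=ab^2+\ve$ has modulus $\asymp r^2$ and argument bounded away from $0$. Hence $\dist(b',I)\gtrsim_\theta1$, and $W(b')=O_\theta(\eta)$. As $\theta$ is arbitrary,
$$W(b)=S(b)+o(\eta r^{-1/2})=(2+o(1))\,\eta\,|b|^{-1/2}.$$
By Corollary \ref{cor:key} (2) and one more use of Lemma \ref{lem:rec} (2),
$$d(\de)-F(\de)=\frac{1+o(1)}{2\pi\log2}D_n^{-1/2}W(b)+O(\eta^2)=\frac{4+o(1)}{3\pi^2\log2}\,\de_n^{5/6}|\tau|^{-1/2}.$$
Thus the functions $\tau\mapsto\de_n^{-5/6}(d-F)(\de_n+\tau\de_n^{4/3})$ converge locally uniformly on $\C\sms\R$. By Theorem \ref{thm:main} their second derivatives are locally uniformly bounded, so their first derivatives converge as well. Since $v\to1$, we get
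$$\sqrt{|\de|}\,(d-F)'_v(\de)\to\frac4{3\pi^2\log2}\,\frac{\partial|\tau|^{-1/2}}{\partial\re\tau}=-\frac2{3\pi^2\log2}\,\frac{\re\tau}{|\tau|^{5/2}}.$$
Finally $\sqrt{|\de|}\,F'_v(\de)\to\Omega_{-2}(0)$, and the theorem follows.
\end{proof}

\end{document}
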